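\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\on}{\operatorname}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\an}{\mathsf{a}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\ad}{\on{ad}}
\newcommand{\ran}{\on{ran}}
\newcommand{\wind}{\on{wind}}
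\newcommand{\ol}{\overline}

\begin{document}

\title{K\"ahler structures on\\ Hamiltonian loop group spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact, simple, simply connected Lie group, and $\M$ a
Hamiltonian $LG$-space with proper moment map. We prove that every invariant
K\"ahler structure on $\M$ determines a compact Riemann surface $\Sigma$
bounded by the circle. Up to conditions of finite order at a fixed finite
set of points, the isotropy algebras of the complexified action consist of
the holomorphic sections of Lie algebra bundles over $\Sigma$, and the moment
map is the boundary value of a meromorphic connection. If $\Sigma$ has genus
$g$, the associated q-Hamiltonian space has dimension at least $2g\dim G$,
with equality only for coverings of moduli spaces of framed bundles. We also
find all invariant K\"ahler structures on the coadjoint orbits of $LG$.
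\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Let $G$ be a compact, simple, simply connected Lie group, with loop group
$LG$. A compact q-Hamiltonian $G$-space $M$, with moment map
$\Phi\colon M\to G$, determines an infinite-dimensional symplectic manifold
$\M$, the pull-back under $\Phi$ of the fibration of based paths in $G$. It
carries a Hamiltonian $LG$-action with proper moment map, and all such spaces
arise in this way \cite{amm}. Since $M$ need not even be almost complex (the
$4$-sphere is a q-Hamiltonian $\on{SU}(2)$-space \cite{amw}), the place to
look for K\"ahler geometry is $\M$. Alekseev and Meinrenken \cite{am}
described $\M$ through the Atiyah algebroid of the path fibration, and for a
conjugacy class they exhibited the standard K\"ahler structure as a
polarization of this algebroid. The other basic example is $M=G^{2g}$. Here
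$\M$ is the moduli space of flat connections on a surface with one boundary
circle, and it becomes K\"ahler once a complex structure on the surface is
chosen \cite{do,mw}.

We will show that a Riemann surface is present in \emph{every} example.
Suppose $\M$ has an invariant K\"ahler structure. The action then extends to
$LG^\C$, with isotropy algebras $\h_x\subset L\g^\C$. Our main result,
Theorem \ref{th:main}, produces a unique compact Riemann surface $\Sigma$
with boundary $S^1$, and a divisor $\Delta$ in its interior, both independent
of $x\in\M$, such that
\[ \Gamma(\E_x(-\Delta))\subset \h_x\subset \Gamma(\E_x). \]
Here $\E_x$ is a holomorphic bundle of Lie algebras over $\Sigma$, whose
fibers away from $\Delta$ are isomorphic to $\g^\C$, and $\Gamma$ denotes
boundary values of holomorphic sections. The value of the moment map at $x$,
which is a connection on the circle, extends to a meromorphic connection on
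$\E_x$ with poles only at $\Delta$. Thus the points of $\M$ are bundles with
connection on one and the same surface, together with additional data at
finitely many fixed points. We do not classify these local data.

The genus $g$ of $\Sigma$ is an invariant of the K\"ahler structure, and it
satisfies
\[ \dim M\ge 2g\dim G. \]
Equality forces $\M$ to be a covering of a moduli space of framed holomorphic
bundles on $\Sigma$ (Corollary \ref{cor:genus}). At the other extreme, the
invariant K\"ahler structures on a coadjoint orbit are exactly the
reparametrizations of the standard one (Theorem \ref{th:orbits}). They form
the space $\on{Diff}(S^1)/S^1$, or $\on{Diff}(S^1)/\on{PSL}(2,\R)$ if the
conjugacy class is a point.

The proof has two parts. In the first part we fix $x$, and obtain the surface
as the normalized spectrum of the algebra of traces of the adjoint
representation of $\h_x$. We make no assumption on the polarization class of
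the complex structure. This part is an analytic counterpart of the theorem,
due to Ostapenko \cite{os} and developed by Abedin \cite{ab}, that lattices in
$\g^\C(\!(z)\!)$ come from algebraic curves; the prototype of such results is
the Krichever correspondence \cite{sw}. Finding a Riemann surface in the
spectrum of an algebra of functions on the circle goes back to Wermer
\cite{we} and Bishop \cite{bi}.

In the second part we show that $\Sigma$ and $\Delta$ cannot vary with $x$,
using the maximum principle and the compactness of $\M/LG$. For $\Sigma$ we
apply it to the Dirichlet integral of a harmonic function with given boundary
values. Plurisubharmonicity of energy is known from the work of Tromba
\cite{tr} and Toledo \cite{to} on closed surfaces, and the recovery of a
surface from its boundary data follows Belishev \cite{be}.

\section{Review of Hamiltonian loop group spaces}
This Section fixes our conventions. For background we refer to \cite{ps} on
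loop groups, and to \cite{amm,mw} on their Hamiltonian actions.

\subsection{Sobolev spaces}\label{subsec:sob}
Put $n=\dim G$. We fix an invariant inner product $\cdot$ on $\g$, and extend
it bilinearly to $\g^\C$. Let $S^1=\R/\Z$, and let $\Lambda$ be the Fourier
multiplier $1+2\pi|k|$. We write $H^r$ for the Sobolev space of functions on
$S^1$, with norm $\|y\|_r=\|\Lambda^ry\|_{L^2}$; the values are in $\C$, $\g$
or $\g^\C$ according to context. Let $P_+$ be the projection to the Fourier
modes $k\ge0$, and put $P_-=1-P_+$ and $K=P_+-P_-$.

Fix an integer $s\ge4$. Loops are of class $H^s$, and connections on the
circle are of class $H^{s-1}$. For a subspace $W\subset H^s$ we denote by
$W_r$ its closure in $H^r$. An operator is called \emph{smoothing} if it has
finite rank and is bounded from $H^{1-s}$ to $H^s$.

A complex vector space of $C^1$ functions on $S^1$ without common zero
contains a nowhere vanishing function, since vanishing at a point has real
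codimension two. For the same reason, a space of $\g^\C$-valued functions
whose values span $\g^\C$ at every point contains a frame.

\subsection{Loop group spaces}
Let $(\M,\Omega,\Psi)$ be a connected Hamiltonian $LG$-space with proper
moment map. Thus $\M$ is a Hilbert manifold, $\Omega$ is an invariant weak
symplectic form, and $\Psi$ is a proper equivariant map to the space of
connections on $S^1$. Writing $\varrho_x\colon L\g\to T_x\M$ for the
infinitesimal action and $\nabla=\nabla_x=d+\ad\Psi(x)$, we have
\begin{equation}\label{eq:moment}
\Omega(\varrho_x\xi,v)=\int_{S^1}\xi\cdot d\Psi(v),\qquad
d\Psi(\varrho_x\zeta)=\nabla\zeta.
\end{equation}
The based loop group $L_0G$ acts freely, and $M=\M/L_0G$ is the compact
q-Hamiltonian space associated to $\M$ \cite[Section 8]{amm}. In particular,
$\varrho_x$ is Fredholm of index $n-\dim M$. Every orbit meets the compact set
on which $\Psi$ is a constant connection in the fundamental alcove.

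\subsection{Bordered surfaces}
A \emph{bordered surface} is a compact connected Riemann surface $\Sigma$
together with an oriented $H^s$-diffeomorphism $S^1\to\partial\Sigma$.
Isomorphisms are required to be the identity on $S^1$. Let
$\Oo(\Sigma)\subset H^s$ be the algebra of functions having a holomorphic
extension to $\Sigma$.

Suppose $\Gamma\subset L\g^\C$ is a Lie subalgebra, which is a free
$\Oo(\Sigma)$-module on a basis $y_1,\ldots,y_n$ forming a frame along $S^1$.
Its structure constants define a holomorphic family $\E$ of Lie algebras over
$\Sigma$. We call $\E$ a \emph{framed Lie algebra bundle}, and write
$\Gamma=\Gamma(\E)$. The fibers may degenerate. They do so exactly on the
\emph{discriminant} of $\E$, the zero divisor of $\det(y_i\cdot y_j)\in
\Oo(\Sigma)$. Indeed, the remaining fibers are semisimple by Cartan's
criterion, and hence isomorphic to $\g^\C$ by rigidity. We will use that
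holomorphic vector bundles over $\Sigma$ are trivial.

\section{K\"ahler structures}
\subsection{Definition and examples}
\begin{definition}
A \emph{K\"ahler structure} on $\M$ is an $LG$-invariant structure of complex
Hilbert manifold, such that $\Omega(\cdot,J\cdot)$ is symmetric and positive
definite.
\end{definition}
Taking the quotient by $L_0G$, the eigenbundles of $J$ give a polarization of
the Atiyah algebroid $T\M/L_0G\to M$, as considered in \cite[Section 7.2]{am}.
Given a K\"ahler structure, put
\[ \an_x\colon L\g^\C\to T_x\M,\quad \xi+i\eta\mapsto
\varrho_x\xi+J\varrho_x\eta, \]
and
\[ \h_x=\ker\an_x,\qquad k_x=\dim_\C\on{coker}\an_x. \]
Since $\an$ is an action by holomorphic vector fields, $\h_x$ is a closed
subalgebra. It is the pre-image of $T^{0,1}_x\M$ under the complex linear
extension of $\varrho_x$. Hence
\begin{equation}\label{eq:isotropic}
\int_{S^1}y\cdot\nabla y'=0,\qquad \frac1i\int_{S^1}\ol y\cdot\nabla y\ge0,
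\qquad y,y'\in\h_x.
\end{equation}

\begin{example}\label{ex:orbit}
If $M$ is a conjugacy class, then $\M$ is a coadjoint orbit. For its
\emph{standard} K\"ahler structure \cite{ps,am}, and for $\Psi(x)$ constant,
$\h_x$ is spanned by the eigenfunctions of
$\frac1i\nabla_{\partial/\partial t}$ with non-negative eigenvalue.
\end{example}
\begin{example}\label{ex:moduli}
For a bordered surface $\Sigma$ of genus $g$, the space of flat
$G$-connections, modulo gauge transformations trivial on the boundary, is a
K\"ahler manifold $\M(\Sigma)\cong LG^\C/\on{Hol}(\Sigma,G^\C)$ with
$M=G^{2g}$. See \cite{do,mw}. Here $\h_x$ consists of the holomorphic sections
of the adjoint bundle.
\end{example}

\subsection{The isotropy algebras}
The following definition isolates the properties of $\h_x$ that we need.
\begin{definition}
A subalgebra $\h\subset L\g^\C$ is \emph{positive} if it is the range of an
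idempotent $\Pi$ such that
\begin{enumerate}
\item[(P1)] $\Pi$ is bounded on $H^r$ for $1-s\le r\le s$;
\item[(P2)] $\Pi+\ol\Pi-1$ is smoothing;
\item[(P3)] the self-adjoint part of $K(2\Pi-1)$ is positive and invertible in
the Calkin algebra of $H^{1/2}$.
\end{enumerate}
\end{definition}
Note that $\h_r=\Pi H^r$, so that $\h_r=\h_{1/2}\cap H^r$ for $r\ge1/2$. A
subalgebra of $\h$ cut out by finitely many $H^{1-s}$-continuous functionals
is again positive, since it suffices to change $\Pi$ by a smoothing operator.
The interpolation argument below is close to the construction of the strong
symplectic completion of $T\M$ in \cite{lms}.

\begin{proposition}\label{prop:positive}
If $\Psi(x)$ is smooth, then $\h_x$ is positive. For every $x$, the real
linear map $\on{Im}\colon\h_x\to L\g$ is Fredholm of index $n-\dim M+2k_x$.
\end{proposition}
\begin{proof}
We omit the subscript $x$. The kernel $\g_0$ of $\varrho$ lies in
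$\ker\nabla$, so it consists of smooth loops. Choose a finite-dimensional
complement $F$ to $\ran\varrho$, and put $T^r=H^r/\g_0\oplus F$, so that
$T^s=T_x\M$. By \eqref{eq:moment}, and since $d\Psi(F)\subset H^{s-1}$, the
form $\Omega$ defines bounded maps $T^r\to(T^{1-r})^*$ for $1-s\le r\le s$.
They agree with $\nabla$ up to finite rank, hence are Fredholm of index $0$.
For $r=s$ the map is injective, and so it is an isomorphism. By duality and
interpolation the same holds for all $r$. Since $J$ is bounded on $T^s$ and
preserves $\Omega$, it is bounded on $T^{1-s}$ by duality, and on all $T^r$
by interpolation. On $T^{1/2}$ the form $\Omega(\cdot,J\cdot)$ is then
bounded, non-negative and strongly non-degenerate. It is therefore equivalent
to the inner product.

Let $b\colon T^r\to H^r$ be the projection along $F$, followed by the
$L^2$-orthogonal lift. Then $b\varrho-1$ and $\varrho b-1$ are smoothing.
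Complexify, and let $Q=\frac12(1+iJ)$ be the projection to $T^{0,1}$. The
finite rank operator $\lambda=(1-\varrho b)Q\varrho$ has a right inverse
$\sigma\colon\ran\lambda\to H^s$. Put
\[ \Pi=bQ\varrho\,(1-\sigma\lambda)+(1-b\varrho). \]
Then $\varrho\Pi=Q\varrho(1-\sigma\lambda)$ takes values in $T^{0,1}$, and
$\Pi y=y$ whenever $\varrho y\in T^{0,1}$. So $\Pi$ is an idempotent with
range $\h$, and (P1) holds. Since $\Pi-bQ\varrho$ is smoothing, so does (P2).
Modulo compact forms on $H^{1/2}$ we have
\[ \Omega(\ol{\varrho y},J\varrho y)\equiv
\frac1i\int_{S^1}\ol y\cdot\nabla\big((2\Pi-1)y\big)\equiv
\langle K(2\Pi-1)y,y\rangle_{1/2}, \]
which gives (P3).

Finally, $\on{Im}\colon\h\to L\g$ has kernel $\g_0$, and its range is the
kernel of the map $\eta\mapsto J\varrho\eta\in\on{coker}\varrho$. The range of
this last map has real codimension $2k$. Hence the index is
$\on{ind}\varrho+2k$.
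\end{proof}

\subsection{The complexified action}
\begin{proposition}\label{prop:action}
The action of $LG$ on $\M$ extends to a holomorphic action of $LG^\C$.
\end{proposition}
\begin{proof}
Since $LG^\C$ is simply connected, it suffices to show that solutions of
$\dot x=\an_x(\xi_\tau+i\eta_\tau)$ exist for as long as the continuous path
$\xi_\tau+i\eta_\tau$ is defined. The operator
$A_x=d\Psi\circ J\varrho_x\colon H^s\to H^{s-1}$ is symmetric, by
\eqref{eq:moment}, and it is uniformly bounded for $\Psi(x)$ in the alcove. By
duality and interpolation the same is true of $A_x\colon H^r\to H^{r-1}$ for
$1\le r\le s$. Gauge invariance now gives
\[ \sum_{j\le r-1}\|\nabla^jA_x\eta\|_0\le C\sum_{j\le r}\|\nabla^j\eta\|_0
\qquad\text{for all }x\in\M. \]
Along a solution, $\mu=\Psi(x)$ satisfies $\dot\mu=\nabla\xi+A_x\eta$.
Expanding the covariant derivatives, we find
$\|\dot\mu\|_{r-1}\le C_r(1+\|\mu\|_{r-1})$ for $r=1,\ldots,s$. Here $C_1$ does
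not depend on $\mu$, and $C_r$ depends only on a bound for $\|\mu\|_{r-2}$. By
Gronwall's inequality and induction on $r$, the path $\mu$ is Lipschitz in
$H^{s-1}$ on bounded time intervals. Since $\Psi$ is proper, $x$ stays in a
compact set.
\end{proof}

\section{The surface of a positive subalgebra}\label{sec:surface}
In this Section we prove the following result. Its conclusion is invariant
under $\Ad(LG)$, so by Proposition \ref{prop:positive} it applies to all of
the $\h_x$.

\begin{theorem}\label{th:surface}
Let $\h\subset L\g^\C$ be a positive subalgebra. There exist a bordered
surface $\Sigma$, a framed Lie algebra bundle $\E$ over $\Sigma$ whose fibers
are spanned by $\h$, and a function $\phi\in\Oo(\Sigma)$ without zeros on
$S^1$, such that
\[ \phi\,\Gamma(\E)\subset\h\subset\Gamma(\E). \]
The surface is unique: if $\h$ is contained in the space of sections of a
framed Lie algebra bundle over $\Sigma'$, then $\Sigma'\cong\Sigma$.
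\end{theorem}

We will use the language of Toeplitz subspaces from Appendix
\ref{subsec:toeplitz}. By (P3), the operator
\[ P_+\Pi+P_-(1-\Pi)=\tfrac12\big(1+K(2\Pi-1)\big) \]
is Fredholm on $H^{1/2}$. It is the direct sum of $P_+|_{\ran\Pi}$ and
$P_-|_{\ker\Pi}$. Hence $\h_{1/2}$ is a Toeplitz subspace.

\subsection{Values at points}
\begin{lemma}\label{lem:values}
Let $t_0\ne t_1$, and let $\lambda_0,\lambda_1\in\g^\C$ be not both zero. The
functional $\ell(y)=\lambda_0\cdot y(t_0)+\lambda_1\cdot y(t_1)$ is not
$H^{1/2}$-continuous on $\h$. In particular, evaluation
$\h\to\g^\C\oplus\g^\C$ at two distinct points is onto.
\end{lemma}
\begin{proof}
For $\epsilon>0$ define $v_\epsilon\in H^{1/2}$ by
$\langle y,v_\epsilon\rangle_{1/2}=\ell(\Lambda^{-\epsilon}y)$. Its Fourier
coefficients are the conjugates of
$(1+2\pi|k|)^{-1-\epsilon}(\lambda_0e^{2\pi ikt_0}+\lambda_1e^{2\pi ikt_1})$.
By Abel summation, $\|v_\epsilon\|_{1/2}\to\infty$ as $\epsilon\to0$, while
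$\langle Kv_\epsilon,v_\epsilon\rangle_{1/2}$ stays bounded. Hence the unit
vectors $w_\epsilon=v_\epsilon/\|v_\epsilon\|_{1/2}$ tend weakly to $0$, and
$\langle Kw_\epsilon,w_\epsilon\rangle_{1/2}\to0$.

By (P1), $\Pi_z=\Lambda^z\Pi\Lambda^{-z}$ is a bounded holomorphic family of
operators on $H^{1/2}$ for $\on{Re}z$ near $0$. So $\Pi_\epsilon\to\Pi$ in
norm. If $\ell$ were $H^{1/2}$-continuous on $\h$, then
$\Pi_\epsilon^*v_\epsilon$ would be bounded, and so $\Pi^*w_\epsilon\to0$. For
$y=Kw_\epsilon$ this gives
\[ \langle K(2\Pi-1)y,y\rangle_{1/2}
=2\langle Kw_\epsilon,\Pi^*w_\epsilon\rangle_{1/2}
-\langle Kw_\epsilon,w_\epsilon\rangle_{1/2}\to0, \]
contradicting (P3).
\end{proof}

\subsection{The trace algebra}
Let $B$ be the unital associative algebra of $\on{End}(\g^\C)$-valued
functions generated by $\ad\h$. The \emph{trace algebra} $R\subset H^s$ is the
closed subalgebra generated by the traces of elements of $B$. It contains the
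products $y\cdot y'$ for $y,y'\in\h$, hence it separates points by Lemma
\ref{lem:values}. Choose a frame $y_1,\ldots,y_n\in\h$, regard it as an
invertible matrix function $Y$, and put $\delta=\det(y_i\cdot y_j)\in R$.

\begin{proposition}\label{prop:trace}
There is a nowhere vanishing function $c\in R$ such that
\begin{equation}\label{eq:sandwich}
c\,\delta\,\h\subset c\,YR^n\subset\h.
\end{equation}
The space $R_{1/2}$ is a Toeplitz subspace, and there is an idempotent $\pi$,
bounded on $H^r$ for $1/2\le r\le s$, with $\pi H^r=R_r$.
\end{proposition}
\begin{proof}
By a theorem of Razmyslov \cite{ra} (see \cite[Section 1.4]{ro}), there is a
multilinear polynomial $p(a_1,\ldots,a_{n^2},b_1,\ldots,b_m)$, alternating in
the $a_i$, whose values on $n\times n$ matrices are scalar matrices, not all
zero. Since it is alternating in $n^2$ variables, it absorbs traces:
\[ \sum_i p(a_1,\ldots,ua_i,\ldots,a_{n^2},b_1,\ldots,b_m)=
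n\on{tr}(u)\,p(a_1,\ldots,a_{n^2},b_1,\ldots,b_m). \]
Let $I\subset B$ be the span of the values of $p$ on $B$. It consists of
scalar functions, so $I\subset R$, and we have $I\h\subset\h$ and
$\on{tr}(B)I\subset I$. Therefore $RI\h\subset\h$. Since $\g^\C$ is simple,
Lemma \ref{lem:values} and Burnside's theorem show that $B$ takes all values
in $\on{End}(\g^\C)$ at every point. So $I$ has no common zero, and we choose
$c\in I$ nowhere vanishing. Then $cYR^n\subset\h$. Cramer's rule gives
$\delta\h\subset YR^n$, which proves \eqref{eq:sandwich}.

By Lemma \ref{lem:toeplitz}, it follows that $cYR_{1/2}^n$ is Toeplitz, and
hence so is $R_{1/2}$. The same Lemma shows that $\h_r/c\delta\h_r$ is a
finite-dimensional space independent of $r\in[1/2,s]$. So $cYR_r^n$ is cut out
of $\h_r$ by a finite set of $H^{1/2}$-continuous functionals, the same for
all $r$. A finite rank modification of $\Pi$ gives an idempotent onto
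$cYR^n_r$. Conjugate it by $cY$, and let $\pi$ be a diagonal entry.
\end{proof}

\subsection{Real parts}
To control the spectrum of $R$ near the circle we need peak functions. We
obtain them by transferring property (P2) from $\h$ to $R$.

\begin{lemma}\label{lem:real}
There are finitely many $H^{1/2}$-continuous functionals such that every real
function $u\in H^{s-1}$ in their kernel is the real part of an element of
$R_{s-1}$.
\end{lemma}
\begin{proof}
We compute in the Calkin algebra of $H^{1/2}$. Multiplication operators give a
$*$-homomorphism from $C(S^1)$ to this algebra, whose image commutes with
$P_+$. Let $e$ be the class of $P_+$ followed by a parametrix of
$P_+|_{R_{1/2}}$. It is an idempotent of the form $e=P_++Z$ with
$Z=P_-ZP_+$, and $e\pi=\pi$, $\pi e=e$. For any function $f$ we have
\[ (1-e)fe=fZ-Zf. \]
This vanishes for $f\in R$, since $R$ is an algebra. By Fuglede's theorem $Z$
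then commutes with $\ol f$ as well, and by Stone--Weierstrass it commutes with
all of $C(S^1)$. Thus $(1-\pi)f\pi$ is compact for every $f\in H^s$.

Let $\pi$ act componentwise on vector-valued functions. The operator
$L=\delta Y^{-1}\Pi$ takes values in $R^n_{1/2}$, so
$(1-\pi)\Pi=(1-\pi)\delta^{-1}Y\pi L$ is compact. By (P2), it follows that
\[ T=\pi\Pi+\ol\pi\,\ol\Pi \]
is a compact perturbation of the identity on $H^{1/2}$. Since $T$ is bounded on
$H^s$, interpolation shows that the same is true on $H^{s-1}$. The index is
$0$ on both spaces. Passing from $H^{1/2}$ to $H^{s-1}$, the kernel can only
decrease and the cokernel can only increase, so neither changes. Hence
$TH^{s-1}$ is cut out by finitely many $H^{1/2}$-continuous functionals. It is
contained in $(R_{s-1}+\ol R_{s-1})\otimes\g$, and the Lemma follows by
considering the functions $u\,\xi$ for a fixed non-zero $\xi\in\g$.
\end{proof}

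By Lemma \ref{lem:toeplitz}, for $f\in R$ and $z\notin f(S^1)$,
\begin{equation}\label{eq:wind}
\dim R/(f-z)R=\wind(f-z).
\end{equation}
We call $(f,D)$ a \emph{boundary chart} if $f\in R$, and $D\subset\C$ is an
open disc such that $f$ embeds $f^{-1}(\ol D)\subset S^1$ as a single arc,
transverse to $\partial D$, which divides $D$ into a part $D^+$ of winding
number $1$ and a part $D^-$ of winding number $0$. This condition is stable
under $C^1$-small perturbations of $f$.

\begin{lemma}\label{lem:chart}
For every $t_0\in S^1$ there is a boundary chart with $f(t_0)\in D$.
\end{lemma}
\begin{proof}
Functions vanishing near $t_0$ are dense in $H^{1/2}$. So we can choose a
finite-dimensional space $V$ of smooth functions, vanishing on a neighborhood
$U$ of $t_0$, on which the functionals of Lemma \ref{lem:real} take all their
values. There are smooth functions $u_0\ge0$ supported in $U$, of arbitrarily
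small $H^{1/2}$-norm, with a unique and non-degenerate maximum $u_0(t_0)=1$.
Correcting $u_0$ by a small element of $V$, we find $f\in R_{s-1}$ such that
$\on{Re}f$ has a unique and non-degenerate maximum at $t_0$.

Since $u\mapsto u'(t_0)$ is not $H^{1/2}$-continuous, Lemma \ref{lem:real}
also gives $f_1\in R_{s-1}$ with $f_1'(t_0)\neq0$. We may take $f_1'(t_0)=i$.
Adding a small real multiple of $f_1$ to $f$ preserves the maximum, and
achieves $f'(t_0)\ne0$. Let $D$ be a small disc around $f(t_0)$. One side of
the arc has winding number $0$. The other has winding number $\pm1$, and the
sign is positive by \eqref{eq:wind}. Finally, approximate $f$ by an element of
$R$.
\end{proof}

\subsection{The spectrum}
Let $X\supset S^1$ be the spectrum of the Banach algebra $R$. We regard
elements of $R$ as functions on $X$. They attain their maximum modulus on
$S^1$, since the spectral radius in $H^s$ is the supremum norm.

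\begin{proposition}\label{prop:spectrum}
The space $X\setminus S^1$ is a complex curve with finitely many singular
points. The normalization $\Sigma$ of $X$ is a bordered surface, and
$R\subset\Oo(\Sigma)$. Any bordered surface $\Sigma'$ with
$R\subset\Oo(\Sigma')$ is isomorphic to $\Sigma$.
\end{proposition}
\begin{proof}
If $\chi\in X\setminus S^1$, the ideal $\ker\chi$ has no common zero on $S^1$,
so it contains a function $f$ vanishing nowhere on $S^1$. By \eqref{eq:wind},
the algebras $R/(f-z)R$ for small $z$ form a holomorphic vector bundle of
finite-dimensional algebras over a disc. Its analytic spectrum is a curve of
pure dimension one, finite over the disc. Its points are the characters of $R$
with $|f|$ small, and the elements of $R$ are holomorphic on it. With the
reduced structure, they embed it locally. This makes $X\setminus S^1$ a
complex curve.

Let $(f,D)$ be a boundary chart. By \eqref{eq:wind}, there is no point of $X$
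over $D^-$, and $f$ is biholomorphic over $D^+$. Suppose that $\chi\in X$ lies
over a point $z=f(t)$ of the arc. Choose $w\in D^-$ such that $z$ is the
unique point of $f(S^1)$ nearest to $w$. Then $h=(z-w)/(f-w)$ lies in $R$, and
$|h|<1$ on $S^1\setminus\{t\}$, while $\chi(h)=h(t)=1$. Hence
\[ |\chi(f')|\le\lim_{j\to\infty}\|f'h^j\|_\infty=|f'(t)|
\qquad\text{for all }f'\in R, \]
which forces $\chi=t$. Thus $f$ maps $f^{-1}(D)\subset X$ homeomorphically
onto the union of $D^+$ and the arc. Composing with a Riemann map, we get a
chart for $X$ as a Riemann surface with boundary. The Riemann map has $H^s$
boundary values: it is $C^{s-1}$ by the Kellogg--Warschawski theorem
\cite[Chapter 3]{po}, so the argument of its derivative is in $H^{s-1}$, and
the Hilbert transform preserves $H^{s-1}$.

So $X$ is smooth near $S^1$, and by compactness it has finitely many singular
points. The normalization has no closed component, since $R$ separates the
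points of $X$. Hence it is connected. If $R\subset\Oo(\Sigma')$, evaluation
gives a holomorphic map $\Sigma'\to X$ which is the identity on $S^1$. It lifts
to a map $\Sigma'\to\Sigma$ of degree one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:surface}]
Write $\Oo=\Oo(\Sigma)$. For $f\in\Oo$, the integral
$\frac1i\int_{S^1}\ol f\,df$ is the Dirichlet integral of $f$ over $\Sigma$.
By the trace theorem, this gives
$\|f\|_{1/2}\le C(\|P_+f\|_{1/2}+\|f\|_0)$. So $P_+$ has finite-dimensional
kernel on $\Oo_{1/2}$. Since $R_{1/2}$ is Toeplitz and $R=R_{1/2}\cap H^s$, we
conclude that $\Oo/R\subset H^{1/2}/R_{1/2}$ is finite-dimensional.

The annihilator of the $R$-module $\Oo/R$ is therefore cut out of $R$ by
finitely many $H^{1/2}$-continuous functionals. If it had a common zero
$t\in S^1$, evaluation at $t$ would be $H^{1/2}$-continuous on $R$, and hence
on $\h\subset\delta^{-1}YR^n$. This contradicts Lemma \ref{lem:values}. So
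there is a function $c'$, vanishing nowhere on $S^1$, with $c'\Oo\subset R$.

By \eqref{eq:sandwich}, the components of elements of $\h$ in the frame $Y$ are
meromorphic on $\Sigma$. They generate a locally free sheaf $\E$ of rank $n$,
lying between $c\,\Oo_\Sigma^n$ and $\delta^{-1}\Oo_\Sigma^n$. It is closed
under the bracket because $\h$ is, so it is a framed Lie algebra bundle. We
have $\h\subset\Gamma(\E)\subset\delta^{-1}Y\Oo^n$, and $\phi=cc'\delta$
satisfies $\phi\,\Gamma(\E)\subset cYR^n\subset\h$. Uniqueness follows from
Proposition \ref{prop:spectrum}, since the traces of $\ad\h$ extend
holomorphically to $\Sigma'$.
\end{proof}

\begin{remark}
Both simplicity and positivity are essential. For a torus, every linear
polarization is a subalgebra. For simple $G$, with triangular decomposition
$\g^\C=\mathfrak n_-\oplus\tf^\C\oplus\mathfrak n_+$, the subalgebra
$L\mathfrak n_+\oplus P_+L\tf^\C$ satisfies (P1) and (P2), but not the
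conclusion of the Theorem.
\end{remark}

\section{Variation of the surface}
Returning to the K\"ahler manifold $\M$, let $\Sigma_x$, $\E_x$ and $R_x$ be
the data defined by $\h_x$. The algebra $R_x$ and the surface $\Sigma_x$ are
constant on $LG^\C$-orbits. We will show that $\Sigma_x$ is constant on $\M$.

\subsection{Local sections}
The algebras $\h_x$ jump where $k_x$ does, so they do not form a bundle. By a
\emph{local section} we mean a holomorphic map $y$ from an open subset of $\M$
to $L\g^\C$, with $y(x)\in\h_x$ for all $x$.

\begin{lemma}\label{lem:sections}
Suppose that $\Psi(x_0)$ is smooth. The values at $x_0$ of local sections form
a positive subalgebra $\h'\subset\h_{x_0}$.
\end{lemma}
\begin{proof}
These values form a subalgebra. It is enough to show that it contains a
subspace of $\h_{x_0}$ cut out by finitely many $H^{1-s}$-continuous
functionals. Let $L=\ker\Pi\subset L\g^\C$, and let $N$ be a complex
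submanifold through $x_0$ with tangent space complementary to $\an_{x_0}(L)$.
It has dimension $k=k_{x_0}$. The map $L\times N\to\M$,
$(\xi,x)\mapsto\exp(\xi).x$ is a local biholomorphism, so it suffices to
construct sections over $N$. For $y\in\h_{x_0}$ and $x\in N$ near $x_0$, write
\[ \an_x(y)=\an_x(Z_xy)+\beta_x(y),\qquad Z_xy\in L,\quad\beta_x(y)\in T_xN. \]
Both terms are holomorphic in $x$, and $Z_{x_0}=0$.

We claim that $|\beta_x(y)|\le C\|y\|_{1-s}$. Let $(\cdot,\cdot)_x$ be the
Hermitian metric. By \eqref{eq:moment}, for $w\in T_x\M$ the functional
$y\mapsto(\an_xy,w)_x$ is given by pairing with a linear combination of
$d\Psi(w)$ and $d\Psi(Jw)$, which lie in $H^{s-1}$. This defines a norm
continuous family of operators $T_x\M\to(L_{1-s})^*$. At $x_0$ it is the
adjoint of $\an\colon L_{1-s}\to T^{1-s}$, in the notation of the proof of
Proposition \ref{prop:positive}. That map is injective with closed range of
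codimension $k$. So the operators are onto for $x$ near $x_0$, and their
kernels $W_x$ form a continuous bundle of rank $k$, non-degenerately paired
with $T_xN$. The claim follows since $(\beta_xy,w)_x=(\an_xy,w)_x$ for
$w\in W_x$.

By Cauchy's estimates, the Taylor coefficients of $\beta(y)$ at $x_0$ are
$H^{1-s}$-continuous in $y$. The germs $\beta(y)$ generate a module over the
Noetherian ring $\Oo_{N,x_0}$, which has a finite set of generators
$\beta(e_i)$. By the Artin--Rees lemma there is an integer $\nu$ such that, if
$\beta(y)$ vanishes to order $\nu$ at $x_0$, then
$\beta(y)=\sum a_i\beta(e_i)$ with $a_i(x_0)=0$. In this case
$x\mapsto(1-Z_x)\big(y-\sum a_i(x)e_i\big)$ is a section with value $y$ at
$x_0$.
\end{proof}

\subsection{Comparison of nearby surfaces}
The topology of $\Sigma_x$ could a priori change with $x$. The next Lemma says
that such changes are confined to small neighborhoods of finitely many
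interior points. All maps in its statement are the identity on $S^1$.

\begin{lemma}\label{lem:family}
Let $x_0\in\M$.
\begin{enumerate}
\item There is a finite set $Z$ of interior points of $\Sigma_{x_0}$ with the
following property. For any compact subsurface
$\Sigma'\subset\Sigma_{x_0}\setminus Z$ containing $S^1$, and for $x$ near
$x_0$, there are embeddings $\Sigma'\to\Sigma_x$ whose Beltrami coefficients
tend uniformly to $0$ as $x\to x_0$.
\item Let $B$ be a holomorphic disc through $x_0$, and let $x_1\in B$,
$x_1\ne x_0$, be sufficiently close to $x_0$. For $x\in B$ near $x_1$ there
are quasiconformal homeomorphisms $\Sigma_{x_1}\to\Sigma_x$, whose Beltrami
coefficients are holomorphic in $x$ and vanish at $x_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\Psi(x_0)$ is smooth. By uniqueness, the surface of $\h'$
is $\Sigma_{x_0}$. A dense subalgebra of the trace algebra of $\h'$ consists
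of functions which extend to holomorphic families $f_x\in R_x$. Using Lemma
\ref{lem:chart}, we choose finitely many of these, forming holomorphic maps
\[ F_x=(f_{1,x},\ldots,f_{m,x})\colon\Sigma_x\to\C^m. \]
We can arrange that they include boundary charts covering $S^1$, and that the
derivative of $f_x=f_{1,x}$ has no zero on $S^1$. Both conditions persist for
$x$ near $x_0$. In particular $F_x$ is generically injective, and no interior
point is mapped to $F_x(S^1)$. So the interior of $\Sigma_x$ is the
normalization of its image $V_x$.

For a linear form $\ell$, a polynomial $P$, and $z\notin\ell F_x(S^1)$, the
residue theorem gives
\begin{equation}\label{eq:residue}
\sum_{\ell F_x(p)=z}P(F_x(p))=\frac1{2\pi i}\int_{S^1}
\frac{P(F_x)\,d(\ell F_x)}{\ell F_x-z}.
\end{equation}
The right hand side is holomorphic in $(x,z)$. For any point outside
$F_{x_0}(S^1)$, a generic $\ell$ maps it outside $\ell F_{x_0}(S^1)$. Hence the
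$V_x$ form a holomorphic family of reduced analytic cycles. Near a smooth point
of $V_{x_0}$ they are graphs, converging to $V_{x_0}$. Applied to the boundary
charts, where the sum has a single term, \eqref{eq:residue} shows that the
convergence is $C^1$ up to the boundary.

(1) Let $Z$ consist of the critical points of $f_{x_0}$ and the points over
singularities of $V_{x_0}$. Extend $f_x-f_{x_0}$ from $S^1$ to a function
$\varphi_x$ on $\Sigma_{x_0}$, by a fixed linear operator with support in a
collar. For $p\in\Sigma'$, there is a unique point $\psi_x(p)\in\Sigma_x$ with
$F_x(\psi_x(p))$ close to $F_{x_0}(p)$ and
\[ f_x(\psi_x(p))=f_{x_0}(p)+\varphi_x(p). \]
This defines the embeddings. Their Beltrami coefficients are
$\ol\partial\varphi_x/\partial(f_{x_0}+\varphi_x)$.

(2) Let $\tilde V$ be the normalization of the complex surface
$\bigcup_{x\in B}\{x\}\times V_x$. Its singular points, and the critical points
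of $\tilde V\to B$, stay away from the boundary. After shrinking $B$, it
follows that $\tilde V\to B$ is a submersion over $B\setminus\{x_0\}$, with
fibers the interiors of the $\Sigma_x$. Shrinking again, the critical points of
the $f_x$ form an unramified covering of $B\setminus\{x_0\}$, with locally
constant multiplicities. Near such a point there is a fiber coordinate $\zeta$
with $f_x=b(x)+\zeta^j$, where $b$ is holomorphic. Repeat the construction of
(1) at $x_1$, using cutoff functions to make $\varphi_x$ equal to
$b(x)-b(x_1)$ near each critical point. Then $\psi_x$ extends to all of
$\Sigma_{x_1}$, preserving $\zeta$. Its Beltrami coefficient is holomorphic in
$x$ since $\varphi_x$ is.
\end{proof}

\subsection{The Dirichlet integral}
For a real function $u\in H^s$, let $q_x(u)$ be the Dirichlet integral of its
harmonic extension to $\Sigma_x$.

\begin{theorem}\label{th:constant}
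The bordered surface $\Sigma_x$ does not depend on $x\in\M$.
\end{theorem}
\begin{proof}
We first show that $x\mapsto q_x(u)$ is continuous, using Lemma
\ref{lem:family}(1). Since points have capacity zero, $q_{x_0}(u)$ is the
infimum of the Dirichlet integrals of extensions of $u$ vanishing near $Z$.
Transplanting these to $\Sigma_x$, and extending by zero, gives
$\limsup q_x(u)\le q_{x_0}(u)$. Conversely, pull the harmonic extensions on
$\Sigma_x$ back to larger and larger $\Sigma'$. They are uniformly bounded, and
a weak limit is an extension of $u$ to $\Sigma_{x_0}$ with Dirichlet integral
at most $\liminf q_x(u)$.

By Lemmas \ref{lem:family}(2) and \ref{lem:dirichlet}, the restriction of
$q_x(u)$ to any holomorphic disc is subharmonic outside a discrete set. Being
continuous, it is subharmonic. It is also $LG$-invariant, so it attains its
maximum on $\M$. Since $\M$ is connected, it is constant.

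Now let $f=u+iv\in H^s$. By Stokes' theorem,
$q_x(u)+q_x(v)-2\int_{S^1}u\,dv$ is a positive multiple of
$\|\ol\partial\tilde f\|^2$, where $\tilde f$ is the harmonic extension of $f$
to $\Sigma_x$. So it vanishes exactly for $f\in\Oo(\Sigma_x)$. Hence the algebra
$\Oo(\Sigma_x)$ does not depend on $x$, and Proposition \ref{prop:spectrum}
completes the proof.
\end{proof}

\section{The structure theorem}
From now on we write $\Sigma$ for the common surface, $g$ for its genus, and
$\Oo=\Oo(\Sigma)$.

\subsection{The dimension formula}
Let $D_x$ be the discriminant of $\E_x$, and put
$l_x=\dim_\C\Gamma(\E_x)/\h_x$.
\begin{proposition}\label{prop:dim}
For all $x\in\M$,
\begin{equation}\label{eq:dim}
\dim M=2g\dim G+\deg D_x+2l_x+2k_x.
\end{equation}
\end{proposition}
\begin{proof}
The framing defines a totally real subbundle $S^1\times\g$ of
$\E_x|_{S^1}$. Its Maslov index is $-\deg D_x$, since the inner product is real
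on $\g$. By the Riemann--Roch theorem for surfaces with boundary
\cite[Appendix C]{ms}, the map $\on{Im}\colon\Gamma(\E_x)\to L\g$ has real
index $n(1-2g)-\deg D_x$. Restriction to $\h_x$ lowers the index by $2l_x$.
Now compare with Proposition \ref{prop:positive}.
\end{proof}

\subsection{The divisor $\Delta$}
Let $\m_x$ be the largest $\Oo$-submodule of $\h_x$. By Theorem
\ref{th:surface}, it is the space of sections of a subsheaf
$\F_x\subset\E_x$ of finite colength. Let $\Delta_x$ be the zero divisor of the
Gram determinant $\det(y_i\cdot y_j)$ of a basis of $\m_x$. Then
\begin{equation}\label{eq:delta}
\Delta_x\ge D_x,\qquad \Gamma(\E_x(-\Delta_x))\subset\h_x,\qquad
\deg\Delta_x=\deg D_x+2\dim\Gamma(\E_x)/\m_x.
\end{equation}

\begin{proposition}\label{prop:divisor}
There is a divisor $\Delta$ in the interior of $\Sigma$ such that
$\Delta_x\le\Delta$ for all $x$, with equality on a dense open subset of $\M$.
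\end{proposition}
\begin{proof}
Near a point $x_0$, choose a holomorphic subbundle $C\subset T\M$ with
$C_{x_0}$ complementary to $\ran\an_{x_0}$. The spaces $\K_x=\an_x^{-1}(C_x)$
form a holomorphic subbundle of $\M\times L\g^\C$, and
$\dim\K_x/\h_x=k_{x_0}-k_x$. By \eqref{eq:dim} and \eqref{eq:delta},
\begin{equation}\label{eq:degree}
\deg\Delta_x=\dim M-2gn-2k_{x_0}+2\dim\K_x/\m_x.
\end{equation}
Now $\m_x$ is the common kernel of the holomorphic bundle maps
$\K\to T\M$, $y\mapsto\an_x(fy)$, for $f\in\Oo$. So each condition
$\deg\Delta_x\le d$ is locally given by the vanishing of holomorphic minors. By
Baire's theorem and the identity theorem, $\deg\Delta_x$ has a maximum $d$. It
is attained on the complement $\M^0$ of a proper analytic subset, and $\m$ is a
holomorphic subbundle over $\M^0$.

Given $x_1\in\M^0$, extend a basis of the module $\m_{x_1}$ to local
holomorphic sections of $\m$, with Gram determinant $\delta_x\in\Oo$. For $x$
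near $x_1$, the function $\delta_x$ has $d$ zeros, and vanishes on $\Delta_x$.
So its divisor is $\Delta_x$. For $f\in\Oo$, it follows that
\[ \sum_{p\in\Delta_x}f(p)=\frac1{2\pi i}\int_{S^1}f\,
\frac{d\delta_x}{\delta_x} \]
is a holomorphic function on $\M^0$. It is bounded by $d\,\|f\|_\infty$, so it
extends to $\M$ by Riemann's extension theorem \cite{ram}. It is
$LG$-invariant, and hence constant by the maximum principle. Since $\Oo$
separates points, $\Delta_x$ is a constant divisor $\Delta$ on $\M^0$.

For arbitrary $x_0$, choose a holomorphic disc $B$ through $x_0$ with
$B\setminus\{x_0\}\subset\M^0$. After shrinking $B$, the bundle $\m$ over the
punctured disc is the kernel of a holomorphic map from $\K|_B$ to a trivial
bundle of finite rank. Since $\dim B=1$, it extends to a subbundle of $\K|_B$.
By continuity, its fiber $\m'$ at $x_0$ is an $\Oo$-submodule of $\m_{x_0}$,
all of whose Gram determinants vanish on $\Delta$. Its codimension is
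$\frac12(d-\deg\Delta_{x_0})$, by \eqref{eq:degree}. Let $\Delta'$ be the
discriminant of the subsheaf of $\F_{x_0}$ generated by $\m'$ over the interior
of $\Sigma$. Then $\Delta'\ge\Delta$ and $\Delta'\ge\Delta_{x_0}$, while
$\deg\Delta'\le d$. Hence $\Delta=\Delta'\ge\Delta_{x_0}$.
\end{proof}

\subsection{The main result}
\begin{theorem}\label{th:main}
Let $G$ be compact, simple and simply connected, and let $\M$ be a connected
Hamiltonian $LG$-space with proper moment map $\Psi$, carrying a K\"ahler
structure. There are a bordered surface $\Sigma$, an effective divisor $\Delta$
in its interior, and for each $x\in\M$ a framed Lie algebra bundle $\E_x$ over
$\Sigma$, with the following properties.
\begin{enumerate}
\item The isotropy algebra of the $LG^\C$-action satisfies
\[ \Gamma(\E_x(-\Delta))\subset\h_x\subset\Gamma(\E_x). \]
\item Away from $\Delta$, the fibers of $\E_x$ are isomorphic to $\g^\C$.
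\item The connection $d+\ad\Psi(x)$ on $S^1$ extends to a meromorphic
connection on $\E_x$, which preserves the bracket and is holomorphic away from
$\Delta$.
\end{enumerate}
The surface $\Sigma$ is unique up to isomorphism.
\end{theorem}
\begin{proof}
Parts (1), (2) and uniqueness follow from Theorems \ref{th:surface} and
\ref{th:constant}, Proposition \ref{prop:divisor}, and \eqref{eq:delta}. For
(3), let $y\in\h_x$. By \eqref{eq:isotropic}, the 1-form $\nabla y$ annihilates
$\Gamma(\E_x(-\Delta))$. By the F.~and M.~Riesz theorem for bordered surfaces,
it is the boundary value of a holomorphic 1-form with values in
$\E_x(-\Delta)^*$. The inner product identifies this bundle with $\E_x$ away
from $\Delta$. Since $\h_x$ contains a frame of $\E_x$ at any given point, the
connection extends as claimed. It preserves the bracket on $S^1$, and hence
everywhere.
\end{proof}

By Example \ref{ex:moduli}, every bordered surface occurs. These examples are
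extremal in the following sense. If $\E$ is a framed Lie algebra bundle with
simple fibers, let $H_\E\subset LG^\C$ be the group of loops whose adjoint
action extends to an automorphism of $\E$. Then $LG^\C/H_\E$ is the moduli
space of framed bundles obtained from $\E$ by changing the framing by a loop.

\begin{corollary}\label{cor:genus}
The genus of $\Sigma$ satisfies $2g\dim G\le\dim M$. If equality holds, then
$LG^\C$ acts transitively, all fibers of $\E_x$ are simple, and $\M$ is an
equivariant holomorphic covering of $LG^\C/H_{\E_x}$.
\end{corollary}
\begin{proof}
The inequality follows from \eqref{eq:dim}. In case of equality, $D_x$, $l_x$
and $k_x$ vanish for all $x$. So all orbits are open, and $\M=LG^\C/H$, where
$H$ has Lie algebra $\Gamma(\E_x)$. The group $H$ acts on its Lie algebra by
$\Oo$-linear automorphisms, so $H\subset H_{\E_x}$. Since derivations of
$\g^\C$ are inner, the two groups have the same Lie algebra.
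\end{proof}

\section{Conjugacy classes}
Suppose that $M$ is a conjugacy class, so that $\M$ is an orbit of the gauge
action on connections. The group $\on{Diff}(S^1)$ of oriented
$H^s$-diffeomorphisms preserves $\M$ and its symplectic form, and normalizes
the $LG$-action. Hence it acts on the set of K\"ahler structures.

\begin{theorem}\label{th:orbits}
Every K\"ahler structure on a coadjoint orbit is obtained from the standard one
by a diffeomorphism of $S^1$. The set of K\"ahler structures is
$\on{Diff}(S^1)/\on{PSL}(2,\R)$ if $M$ is a point, and $\on{Diff}(S^1)/S^1$
otherwise.
\end{theorem}
\begin{proof}
Since $\dim M<\dim G$, the genus is $0$. After a reparametrization, $\Sigma$ is
the unit disc, with $z=e^{2\pi it}$ on the boundary. Choose $x$ with $\Psi(x)$
constant, in a Cartan subalgebra $\tf$. The complex structure is determined by
$\h=\h_x$, and we have
\begin{equation}\label{eq:split}
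\h+\ol\h=L\g^\C,\qquad\h\cap\ol\h=\ker\nabla\supset\tf.
\end{equation}
So $\h$ is the sum of its weight spaces for $\tf$. Since $y\cdot\tau\in\Oo$ for
$y\in\h$ and $\tau\in\tf$, the zero weight space lies in $\Oo\otimes\tf$, and
by \eqref{eq:split} it is all of $\Oo\otimes\tf$. Hence the other weight spaces
are $\Oo$-modules, and $\h=\Gamma(\E_x)$. The weight space for a root $\alpha$
is thus $\Oo\,w_\alpha e_\alpha$, where $e_\alpha$ is a root vector and
$w_\alpha$ vanishes nowhere on $S^1$.

Define $a_\alpha\in\R$ by $\nabla e_\alpha=a_\alpha e_\alpha\,dz/z$, and let
$u_\alpha=z^{a_\alpha}w_\alpha$, a multi-valued function on $S^1$. Call
$\alpha$ integral if $a_\alpha\in\Z$. By \eqref{eq:split} and the Toeplitz
index formula, $w_\alpha w_{-\alpha}\in\Oo$ has no zero if $\alpha$ is
integral, and otherwise has a single zero $p_\alpha=p_{-\alpha}$. By the first
equation in \eqref{eq:isotropic}, the 1-form
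$w_\alpha w_{-\alpha}\,d\log u_\alpha$ extends holomorphically to the disc.
Multiplying $w_\alpha$ by a unit of $\Oo$, we may therefore assume that
$u_\alpha=1$ for integral $\alpha$, and otherwise that
\[ u_\alpha=\Big(\frac{z-p_\alpha}{1-\ol p_\alpha z}\Big)^{\nu_\alpha},\qquad
\nu_\alpha\in a_\alpha+\Z,\quad\nu_\alpha+\nu_{-\alpha}=1. \]
The inequality in \eqref{eq:isotropic} gives $\nu_{\pm\alpha}\ge0$. So
$\nu_\alpha$ is the fractional part of $a_\alpha$.

It remains to show that the points $p_\alpha$ coincide. If $\alpha+\beta$ is a
root, then $u_\alpha u_\beta/u_{\alpha+\beta}\in\Oo$, so its logarithmic
derivative has integral residues. Let $\mathfrak p_p\subset\g^\C$ be the span
of the $e_\alpha$ with $\alpha$ non-integral and $p_\alpha=p$. The condition on
residues shows that $[\mathfrak p_p,\mathfrak p_{p'}]=0$ for $p\ne p'$, and that
$\mathfrak p_p$ is normalized by $\tf$ and by the integral root spaces. So each
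$\mathfrak p_p$ generates an ideal commuting with the others. Since $\g^\C$ is
simple, at most one point $p$ occurs.

If no point occurs, then all roots are integral, $M$ is a point, and $\h$ is the
algebra of Example \ref{ex:orbit}. Otherwise $\Delta$ is supported at $p$. We
move $p$ to $0$ by a M\"obius transformation, and the analysis above again gives
the algebra of Example \ref{ex:orbit}. Thus a K\"ahler structure is equivalent
to a bordered disc in the first case, and to a bordered disc with a marked
interior point in the second.
\end{proof}

\begin{appendix}
\section{Two lemmas from analysis}
\subsection{Toeplitz subspaces}\label{subsec:toeplitz}
We call a closed subspace $W\subset H^{1/2}(S^1,\C^m)$ \emph{Toeplitz} if
$P_+\colon W\to\ran P_+$ is Fredholm, and denote the index by $\on{ind}W$.

\begin{lemma}\label{lem:toeplitz}
Let $W$ be a Toeplitz subspace.
\begin{enumerate}
\item If $Y$ is an invertible matrix function of class $H^s$, then $YW$ is
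Toeplitz, with $\on{ind}YW=\on{ind}W-\wind\det Y$.
\item A Toeplitz subspace $W'\subset W$ has codimension
$\on{ind}W-\on{ind}W'$, and every subspace between $W'$ and $W$ is Toeplitz.
\item Let $1/2\le r\le s$, and suppose that $U=W\cap H^r$ is dense in $W$. If
$f\in H^s$ vanishes nowhere and $fW\subset W$, then $U/fU\cong W/fW$, and this
space has dimension $m\wind f$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $[P_+,Y]$ is compact, (1) follows from the index formula for the Toeplitz
operator $P_+YP_+$. Part (2) is additivity of the index. In (3), the dimension
of $W/fW$ is given by (1) and (2). The map $U/fU\to W/fW$ is injective because
$1/f\in H^s$, and it has dense range.
\end{proof}

\subsection{Subharmonicity}
Let $\Sigma$ be a bordered surface, and $\mu_x$ a holomorphic family of
Beltrami coefficients on $\Sigma$, with $\|\mu_x\|_\infty<1$ and $\mu_{x_1}=0$.
Let $q_x$ be the Dirichlet integral of the harmonic extension of a fixed real
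function $u$, for the complex structure defined by $\mu_x$.

\begin{lemma}\label{lem:dirichlet}
There is a holomorphic function $\Theta$ such that $q_x\ge|\Theta(x)|^2$, with
equality at $x_1$. In particular, $q$ has the sub-mean value property at $x_1$.
\end{lemma}
\begin{proof}
We may assume that $u$ is not constant. Let $h$ be its harmonic extension for
$x=x_1$. For a closed $L^2$-form $\beta$, the integral
$\int_\Sigma dh\wedge\beta$ does not change if $h$ is replaced by another
extension of $u$. If $\beta$ is holomorphic for $\mu_x$, it follows that
\begin{equation}\label{eq:cs}
2\,\Big|\int_\Sigma dh\wedge\beta\,\Big|^2\le q_x\cdot
i\int_\Sigma\beta\wedge\ol\beta,
\end{equation}
with equality for $x=x_1$ and $\beta=\partial h$.

Any $(0,1)$-form $b$ of class $L^2$ is the orthogonal sum of an
antiholomorphic form and $\ol\partial\varphi$, where $\varphi$ vanishes on the
boundary. Put $Sb=\partial\varphi$. Then $b+Sb$ is closed, $\|Sb\|\le\|b\|$, and
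$Sb$ is orthogonal to the holomorphic forms. Define
\[ a_x=(1-S\mu_x)^{-1}\partial h,\qquad\beta_x=a_x+\mu_xa_x. \]
The form $\beta_x=\partial h+\mu_xa_x+S\mu_xa_x$ is closed, and of type $(1,0)$
for $\mu_x$, and it depends holomorphically on $x$. Furthermore,
\[ i\int_\Sigma\beta_x\wedge\ol\beta_x=\|a_x\|^2-\|\mu_xa_x\|^2
=\|\partial h\|^2+\|S\mu_xa_x\|^2-\|\mu_xa_x\|^2\le\|\partial h\|^2. \]
By \eqref{eq:cs}, we may take
$\Theta(x)=\sqrt2\,\|\partial h\|^{-1}\int_\Sigma dh\wedge\beta_x$.
\end{proof}
\end{appendix}

\begin{thebibliography}{99}
\bibitem{ab} R.~Abedin, \emph{Geometrization of solutions of the generalized
classical Yang--Baxter equation and a new proof of the Belavin--Drinfeld
trichotomy}, arXiv:2107.10722.
\bibitem{amm} A.~Alekseev, A.~Malkin, and E.~Meinrenken, \emph{Lie group valued
moment maps}, J. Differential Geom. \textbf{48} (1998), 445--495.
\bibitem{am} A.~Alekseev and E.~Meinrenken, \emph{The Atiyah algebroid of the
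path fibration over a Lie group}, Lett. Math. Phys. \textbf{90} (2009), 23--58.
\bibitem{amw} A.~Alekseev, E.~Meinrenken, and C.~Woodward,
\emph{Duistermaat--Heckman measures and moduli spaces of flat bundles over
surfaces}, Geom. Funct. Anal. \textbf{12} (2002), 1--31.
\bibitem{be} M.~I.~Belishev, \emph{The Calderon problem for two-dimensional
manifolds by the BC-method}, SIAM J. Math. Anal. \textbf{35} (2003), 172--182.
\bibitem{bi} E.~Bishop, \emph{Analyticity in certain Banach algebras}, Trans.
Amer. Math. Soc. \textbf{102} (1962), 507--544.
\bibitem{do} S.~K.~Donaldson, \emph{Boundary value problems for Yang--Mills
fields}, J. Geom. Phys. \textbf{8} (1992), 89--122.
\bibitem{lms} Y.~Loizides, E.~Meinrenken, and Y.~Song, \emph{Spinor modules for
Hamiltonian loop group spaces}, J. Symplectic Geom. \textbf{18} (2020),
889--937.
\bibitem{ms} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and
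symplectic topology}, Amer. Math. Soc., 2004.
\bibitem{mw} E.~Meinrenken and C.~Woodward, \emph{Hamiltonian loop group actions
and Verlinde factorization}, J. Differential Geom. \textbf{50} (1998), 417--469.
\bibitem{os} V.~Ostapenko, \emph{Endomorphisms of lattices of a Lie algebra over
formal power series field}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{315}
(1992).
\bibitem{po} Ch.~Pommerenke, \emph{Boundary behaviour of conformal maps},
Springer, 1992.
\bibitem{ps} A.~Pressley and G.~Segal, \emph{Loop groups}, Oxford University
Press, 1986.
\bibitem{ram} J.-P.~Ramis, \emph{Sous-ensembles analytiques d'une vari\'et\'e
banachique complexe}, Springer, 1970.
\bibitem{ra} Yu.~P.~Razmyslov, \emph{On a problem of Kaplansky}, Izv. Akad. Nauk
SSSR Ser. Mat. \textbf{37} (1973), 483--501.
\bibitem{ro} L.~H.~Rowen, \emph{Polynomial identities in ring theory}, Academic
Press, 1980.
\bibitem{sw} G.~Segal and G.~Wilson, \emph{Loop groups and equations of KdV
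type}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{61} (1985), 5--65.
\bibitem{to} D.~Toledo, \emph{Hermitian curvature and plurisubharmonicity of
energy on Teichm\"uller space}, Geom. Funct. Anal. \textbf{22} (2012),
1015--1032.
\bibitem{tr} A.~J.~Tromba, \emph{Teichm\"uller theory in Riemannian geometry},
Birkh\"auser, 1992.
\bibitem{we} J.~Wermer, \emph{Function rings and Riemann surfaces}, Ann. of
Math. (2) \textbf{67} (1958), 45--71.
\end{thebibliography}

\end{document}
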